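# Non-uniqueness in the pure displacement problem of three-dimensional elasticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ball's Problem 8 asks whether smooth equilibria of a homogeneous, strictly polyconvex body homeomorphic to a ball are determined by their boundary values. We show that they are not, in three dimensions and for injective, orientation-preserving deformations. Uniqueness fails on every smooth bounded domain, for every compressible neo-Hookean or Mooney–Rivlin material and for a large class of Ogden materials. We also construct a strictly polyconvex material for which a twisted round ball has a continuum of global minimizers, all of them smooth diffeomorphisms.

## 1. Introduction

Let $\mathbb M$ be the space of real $3\times3$ matrices and $\mathbb M_+=\{\det F>0\}$. A homogeneous body $\Omega\subset\mathbb R^3$ with stored energy $W$ has energy $E(y)=\int_\Omega W(\nabla y)\,dx$. An *equilibrium* is a solution of
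$$\operatorname{Div}DW(\nabla y)=0 .$$
A *deformation* is an injective map $y\in C^\infty(\overline\Omega;\mathbb R^3)$ with $\det\nabla y>0$ on $\overline\Omega$. Our domains are bounded and smooth, so smooth maps that are $C^1$-close to a deformation are deformations.

We call $W$ *frame-indifferent* if $W(RF)=W(F)$ for $R\in SO(3)$. We call it *strictly polyconvex* if $W(F)=g(F,\operatorname{cof}F,\det F)$ with $g$ strictly convex. A standard example is
$$W_{\rm MR}(F)=|F|^2+|\operatorname{cof}F|^2-6\log\det F-6 .$$
It is nonnegative, vanishes exactly on $SO(3)$, and tends to $\infty$ as $\det F\to0$.

Ball [1, Problem 8] asks to prove or disprove the uniqueness of sufficiently smooth equilibria with given boundary values, when $W$ is strictly polyconvex and $\Omega$ is homeomorphic to a ball.

### Previous results

Uniqueness holds among equilibria with small strain (John [8], extended by Spector and Spector [18]). It also holds for affine data on star-shaped domains (Knops and Stuart [9]). Sufficient conditions for an equilibrium to be the unique minimizer are given by Sivaloganathan and Spector [16] and by Ghoussoub, Kim, Lavenant and Palmer [7]. Bevan, Kružík and Valdman [3] treat related planar functionals.

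The known counterexamples lie outside the setting above.

- Post and Sivaloganathan [14] obtain multiple equilibria on domains with nontrivial topology, such as annuli.
- Székelyhidi [19] constructs irregular weak solutions for polyconvex integrands on planar domains.
- The closest result is due to Spadaro [17]. Using minimal surfaces, he disproved uniqueness for general strictly polyconvex functionals on the two-dimensional disc, even for analytic global minimizers. His examples do not impose the elastic requirements of injectivity, positive Jacobian and blow-up of the energy.

For elasticity the question is still listed as open in [2, 7], and I know of no later solution.

### New results

For $\alpha>1$ let $\Psi(F)=\frac1\alpha\operatorname{tr}\big((F^TF)^{\alpha/2}\big)$.

**Theorem 1 (standard materials, every domain).** *Let $W(F)=\Phi(F)+h(\det F)$, where:*

1. *$h\in C^\infty(0,\infty)$ is convex and $h(t)\to\infty$ as $t\to0$;*
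2. *$\Phi\in C^\infty(\mathbb M_+)$ is frame-indifferent, and for some $\alpha>1$, $A\in\mathbb M_+$ and $c_0\in\mathbb R$,*
$$s^{-\alpha}\big(\Phi(sF)-c_0\big)\to\Psi(FA)\quad\text{in }C^2_{\rm loc}(\mathbb M_+)\text{ as }s\downarrow0 .$$

*Then every bounded smooth domain $\Omega\subset\mathbb R^3$ has two distinct deformations that are equilibria and agree on $\partial\Omega$.*

Hypothesis 2 holds for $\Phi=a|F|^2+b|\operatorname{cof}F|^2$ with $a>0$, $b\ge0$. So $W_{\rm MR}$ on a round ball answers Problem 8 in the negative. The hypothesis also holds for the Ogden energies
$$\Phi=\sum_i a_i\operatorname{tr}C^{\alpha_i/2}+\sum_j b_j\operatorname{tr}(\operatorname{cof}C)^{\beta_j/2},\qquad C=F^TF,$$
whenever $a_i>0$ and $1<\min\alpha_i<2\min\beta_j$.

Let $B$ be the unit ball and $R_\theta$ the rotation by $\theta$ about $e_3$.

**Theorem 2 (a continuum of smooth global minimizers).** *There are $\tau>0$ and a frame-indifferent $W\in C^\infty(\mathbb M_+)$, extended by $+\infty$ outside $\mathbb M_+$, with the following properties.*

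1. *$W(F)=g(F,\operatorname{cof}F,\det F)$, where $g$ is smooth with positive definite Hessian on $\mathbb M\times\mathbb M\times(0,\infty)$.*
2. *$W\ge W_{\rm MR}$, with equality near $SO(3)$, and $W\ge c|F|^4-C$ for some $c>0$.*
3. *$E$ attains its minimum among all $y\in W^{1,1}(B;\mathbb R^3)$ with $y(x)=2R_{\tau x_3}x$ on $\partial B$. Every minimizer is an equilibrium and a $C^\infty$ diffeomorphism of $\overline B$ onto $2\overline B$.*
4. *For every minimizer $y$, the maps $x\mapsto R_\theta\, y(R_{-\theta}x)$ form a circle of minimizers. In particular there are uncountably many.*

Theorem 1 uses large strains and makes no claim about stability. The energy in Theorem 2 is specially constructed, and it is only transversely isotropic. The planar problem is not treated.

### Method

Our approach resembles Maor and Mora's analysis of the traction problem [11]. They do not expand about the configuration dictated by the data. They assign to each deformation its own reference configuration in a finite-dimensional family, the rigid motions, and control the remainder by a rigidity estimate. The load then selects *optimal rotations*, which may form a whole manifold.

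With Dirichlet data there are no free rigid motions and no external load. The internal pressure, however, acts as a load (Lemma 5), and modulated rigid translations of thin layers are cheap enough for it to destabilize them. We use a finite-dimensional family containing these soft modes, built by Lyapunov–Schmidt reduction. For Theorem 2 we prove a rigidity estimate relative to this family and show that the optimal reference configurations form circles.

## 2. Reference configurations

Let $y_t(x)$ be smooth on $I\times\overline\Omega$, where $I$ is a compact interval. Assume that each $y_t$ is an equilibrium, and that $W$ is smooth and strongly elliptic near every $\nabla y_t(x)$. Strong ellipticity means that $D^2W$ is positive on rank-one matrices. Put
$$Q_t(v)=\int_\Omega D^2W(\nabla y_t)[\nabla v,\nabla v],\qquad v\in H^1_0(\Omega;\mathbb R^3).$$

We use two standard facts about strongly elliptic systems [12, Ch. 6]. The first is Gårding's inequality $Q_t(v)\ge c\|\nabla v\|_2^2-C\|v\|_2^2$, which is uniform in $t$. The second is Schauder regularity up to the boundary for the Dirichlet problem.

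Let $V$ be the sum of finitely many of the lowest eigenspaces of the Dirichlet Laplacian on vector fields, and let $\Pi$ be the $L^2$ projection onto $V$. By Gårding's inequality we can take $V$ so large that
$$Q_t(v)\ge c\|\nabla v\|_2^2\qquad\text{whenever }\Pi v=0,\ t\in I. \tag{1}$$
Fix $\gamma\in(0,1)$.

**Lemma 3.** *For $t\in I$ and $a$ in a fixed neighbourhood of $0$ in $V$, there is a unique $y_{t,a}$ near $y_t$ in $C^{2,\gamma}$ such that*
$$y_{t,a}=y_t\text{ on }\partial\Omega,\qquad \Pi(y_{t,a}-y_t)=a,\qquad \operatorname{Div}DW(\nabla y_{t,a})\in V. \tag{2}$$
*It belongs to $C^\infty(\overline\Omega)$ and depends smoothly on $(t,a)$ in $C^{2,\gamma}$. Set*
$$f_t(a)=E(y_{t,a})-E(y_t),\qquad T_ta=\partial_s y_{t,sa}|_{s=0}.$$
*Then $y_{t,a}$ is an equilibrium if and only if $\nabla f_t(a)=0$, and*
$$D^2f_t(0)[a,a]=Q_t(T_ta)=\min\{Q_t(v):\Pi v=a\}. \tag{3}$$

*Proof.* We solve $(1-\Pi)\operatorname{Div}DW(\nabla(y_t+a+w))=0$ for $w\in C^{2,\gamma}$ with zero boundary values and $\Pi w=0$. By (1), Lax–Milgram and Schauder theory, the derivative in $w$ at $a=w=0$ is an isomorphism onto $C^{0,\gamma}\cap V^\perp$. The implicit function theorem applies, uniformly on $I$. Since $V\subset C^\infty(\overline\Omega)$, bootstrapping gives smoothness.

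By (2), $\nabla f_t(a)=-\operatorname{Div}DW(\nabla y_{t,a})$. Differentiating (2) shows that $\Pi T_ta=a$ and that $T_ta$ is $Q_t$-orthogonal to $\ker\Pi$. This gives (3). ∎

For a map $z$ near $y_t$ in $L^2$, we call $y_{t,a}$ with $a=\Pi(z-y_t)$ the *reference configuration of $z$*.

The next lemma is a classical variational bifurcation principle (compare [4]). We include a proof.

**Lemma 4.** *Suppose that $Q_{t_0}$ is positive definite and that $Q_{t_1}$ takes a negative value, for some $t_0,t_1\in I$. Then for every small $\varepsilon>0$ there are $t\in I$ and $0<|a|\le\varepsilon$ with $\nabla f_t(a)=0$.*

*Proof.* Suppose not. Let $I_0$ be the set of $t$ for which $0$ is a local minimum of $f_t$. Such a minimum is strict, because $0$ is an isolated critical point. By (3), $t_0\in I_0$ and $t_1\notin I_0$. We obtain a contradiction by showing that $I_0$ is open and closed.

If $t\in I_0$, then $f_t>0$ on some small sphere, and so is $f_s$ for $s$ near $t$. The minimum of $f_s$ on the enclosed ball is interior, so it is attained at $0$. Thus $I_0$ is open.

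Choose $m>0$ with $|\nabla f_t|\ge m$ on $\{\varepsilon/2\le|a|\le\varepsilon\}$ for all $t$. Choose $\eta\in(0,\varepsilon/2)$ with $f_t<m\varepsilon/2$ on $U=\{|a|<\eta\}$ for all $t$. Let $t\in I_0$, and consider the downward gradient flow of $f_t$ in $\{|a|<\varepsilon\}$.

An orbit from $U$ along which $f_t\ge0$ has length less than $\varepsilon/2$ in the annulus. It therefore stays in a compact subset of the ball and converges to $0$. So $U$ is the disjoint union of the points whose orbits converge to $0$ and the points whose orbits reach $\{f_t<0\}$. Both sets are open, the first because $0$ is a strict local minimum and the only critical point. Since $U$ is connected, the second set is empty. Hence $f_t\ge0$ on the fixed set $U$ for all $t\in I_0$, and $I_0$ is closed. ∎

The Hessian of the pressure, which also governs the uniqueness criterion of [7], enters through the following identity.

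**Lemma 5.** *Let $y$ be a deformation with $\det\nabla y\equiv\lambda$, and let $p$ be smooth on $y(\overline\Omega)$. If $v\in H_0^1$ and $\operatorname{cof}\nabla y:\nabla v=0$, then*
$$\int_\Omega p(y)\,D^2\!\det(\nabla y)[\nabla v,\nabla v]=-\lambda\int_\Omega D^2p(y)[v,v].$$

*Proof.* Write $v=w\circ y$, so that $\operatorname{div}w=0$. The left side equals
$$\int_{y(\Omega)}p\,\big((\operatorname{div}w)^2-\partial_iw_j\,\partial_jw_i\big)=-\int_{y(\Omega)}\big(D^2p[w,w]+2(\nabla p\cdot w)\operatorname{div}w\big).$$
This identity holds for every $w\in H^1_0$, by integration by parts and density. Now change variables back. ∎

## 3. Proof of Theorem 1

A linear change of the reference variable reduces us to $A=I$. Equilibria are preserved by translations and by the rescaling $y\mapsto c\,y(\cdot/c)$. So we may assume $B_1\subset\Omega\subset B_\Lambda$, where $B_r$ is the ball of radius $r$ about $0$.

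We choose $\rho$ large, then $\lambda>0$ small, then an integer $k$ large. Put $L=\Lambda\rho$.

### Step 1. A helical incompressible equilibrium

On $\overline B_L$ let
$$y(x)=r(x_1)R_{x_2}e_1+\lambda(x_3+Lx_2)e_3,\qquad r(x_1)=\sqrt{2x_1+4L}.$$
This is one of Ericksen's universal deformations [6]. Note that $2L\le r^2\le6L$. In the cylindrical frame, the columns of $F=\nabla y$ are
$$r^{-1}e_r,\qquad re_\theta+\lambda Le_3,\qquad \lambda e_3,$$
so $\det F=\lambda$.

The map is injective. Two points with the same image have the same $x_1$, their $x_2$ coordinates differ by $2\pi m$ with $m\in\mathbb Z$, and their $x_3$ coordinates differ by $-2\pi Lm$. In $\overline B_L$ this forces $m=0$.

Let $\mathsf T=D\Psi(F)F^T=(FF^T)^{\alpha/2}$. Its cylindrical components depend only on $r$, and $\mathsf Te_r=r^{-\alpha}e_r$. Hence its spatial divergence is $\big(\mathsf T_{rr}'+(\mathsf T_{rr}-\mathsf T_{\theta\theta})/r\big)e_r$. Define a function $p_\lambda$ of the distance to the axis by
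$$p_\lambda'(r)=\mathsf T_{\theta\theta}/r+(\alpha-1)r^{-\alpha-1}.$$
Then $\operatorname{div}(\mathsf T+p_\lambda I)=0$. Equivalently,
$$\operatorname{Div}\big(D\Psi(\nabla y)+P\operatorname{cof}\nabla y\big)=0,\qquad P:=\lambda^{-1}p_\lambda(y). \tag{4}$$

As $\lambda\to0$ with $\rho$ fixed, the singular values of $F$ converge uniformly to $r,\ r^{-1},\ 0$, and $\mathsf T_{\theta\theta}\to r^\alpha$. So $p_\lambda'$ converges uniformly to
$$p_0'=r^{\alpha-1}+(\alpha-1)r^{-\alpha-1}.$$
The horizontal Hessian of $p_0$ has eigenvalues $p_0''$ and $p_0'/r$. Since $\alpha>1$, both are at least $c\,r^{\alpha-2}$ for large $r$.

### Step 2. Instability

At $F=\operatorname{diag}(\sigma_1,\sigma_2,\sigma_3)$ with $\sigma_1\ge\sigma_2\ge\sigma_3>0$, the standard formula for isotropic elastic moduli [13, Ch. 6] reads
$$
\begin{aligned}
D^2\Psi(F)[G,G]={}&(\alpha-1)\sum_i\sigma_i^{\alpha-2}G_{ii}^2\\
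&+\frac12\sum_{i<j}\left[\frac{\sigma_i^{\alpha-1}-\sigma_j^{\alpha-1}}{\sigma_i-\sigma_j}(G_{ij}+G_{ji})^2+\frac{\sigma_i^{\alpha-1}+\sigma_j^{\alpha-1}}{\sigma_i+\sigma_j}(G_{ij}-G_{ji})^2\right],
\end{aligned}
$$
with limits taken at equal singular values. In particular $D^2\Psi$ is positive definite on $\mathbb M_+$.

Both fractions are at most $C_\alpha\sigma_i^{\alpha-2}$. If $\operatorname{cof}F:G=0$, then $\sum G_{ii}/\sigma_i=0$, which gives $\sigma_3^{\alpha-2}G_{33}^2\le2\sigma_2^{\alpha-2}|G|^2$. By isotropy, for every $F\in\mathbb M_+$,
$$D^2\Psi(F)[G,G]\le C_\alpha(\sigma_1^{\alpha-2}+\sigma_2^{\alpha-2})|G|^2\qquad\text{if }\operatorname{cof}F:G=0. \tag{5}$$

Fix $0\ne\varphi_1\in C_c^\infty(B_1)$. Put $\varphi=\varphi_1(\cdot/\rho)$ and $\omega=\partial_3\varphi$, so that $\int|\nabla\omega|^2=C\rho^{-2}\int\omega^2$. Let $Y$ be the map $y$ with $\lambda=1$, let $\psi=\varphi\circ Y^{-1}$, and define
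$$w(\eta)=(\partial_3\psi,\,0,\,-\lambda\partial_1\psi)(\eta_1,\eta_2,\eta_3/\lambda),\qquad v=w\circ y .$$
Then $\operatorname{div}w=0$, and $w$ has compact support in $y(B_\rho)$. Since $\partial_3Y=e_3$, we have $v=(\omega,0,\lambda\tilde\omega)$ with $\tilde\omega$ independent of $\lambda$. Lemma 5 gives
$$
\begin{aligned}
\mathcal Q&:=\int\Big( D^2\Psi(\nabla y)[\nabla v,\nabla v]+P\,D^2\!\det(\nabla y)[\nabla v,\nabla v]\Big)\\
&=\int \Big(D^2\Psi(\nabla y)[\nabla v,\nabla v]-(\partial_{11}p_\lambda)(Y)\,\omega^2\Big).
\end{aligned}
$$
The last term converges to the corresponding term for $p_0$ as $\lambda\to0$: change variables by $Y$ and integrate by parts once. Since $r^2$ is comparable to $\rho$, (5) yields
$$\limsup_{\lambda\to0}\mathcal Q\le\rho^{(\alpha-2)/2}\big(C\rho^{-2}+C\rho^{-\alpha}-c\big)\int\omega^2 ,$$
with $c,C>0$ independent of large $\rho$. Fix $\rho$, and then $\lambda$, so that $\mathcal Q<0$.

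### Step 3. Strong compression makes the material nearly incompressible

For every integer $k\ge1$ there is $t_k\in(0,1/k)$ with
$$h'\big((1+\tfrac1k)t_k\big)-h'(t_k)\ge k\,t_k^{\alpha/3-1}.$$
Otherwise, summing along a geometric sequence would give $-h'(t)\le Ct^{\delta-1}$ near $0$, with $\delta=\min(\alpha/3,1/2)$. Then $h$ would be bounded above near $0$.

Choose $s_k$ so that $s_k^3\lambda\in[t_k,(1+\frac1k)t_k]$ and $h'(s_k^3\lambda)$ is the mean of the values of $h'$ at the two endpoints. Define $W_k=\Phi_k+h_k(\det)$ by
$$\Phi_k(F)=s_k^{-\alpha}\big(\Phi(s_kF)-c_0\big),\qquad h_k(J)=s_k^{-\alpha}\big(h(s_k^3J)-s_k^3h'(s_k^3\lambda)J\big).$$
The determinant is a null Lagrangian. Hence $z$ is an equilibrium for $W_k$ exactly when $s_kz$ is one for $W$.

We have $\Phi_k\to\Psi$ in $C^2_{\rm loc}$ and $h_k''\ge0$. The choice of $s_k$ gives, with $c>0$ independent of $k$,
$$h_k'(J)\ge ck\ \text{ for }J\ge(1+\tfrac1k)\lambda,\qquad h_k'(J)\le-ck\ \text{ for }J\le(1+\tfrac1k)^{-1}\lambda. \tag{6}$$

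**Claim.** For large $k$, $W_k$ has a smooth equilibrium $y^k$ on $\overline B_L$ such that $y^k\to y$ in $C^1$ and $h_k'(\det\nabla y^k)\to P$ uniformly.

We seek $y^k=R_{x_2}u(x_1)+\lambda(x_3+Lx_2)e_3$ with $u:[-L,L]\to\mathbb R^3$. Its gradient is $R_{x_2}F(u,u')$, where
$$F(u,\xi)=\big[\,\xi\ \big|\ e_3\times u+\lambda Le_3\ \big|\ \lambda e_3\,\big],\qquad \det F=\xi\cdot n,\qquad n=\lambda(u_1,u_2,0).$$
Let $S_k(u,\xi,\mathsf p)=D\Phi_k(F)+\mathsf p\operatorname{cof}F$. By frame indifference, the equilibrium equations become
$$(S_ke_1)'=-e_3\times S_ke_2,\qquad \xi=u',\qquad \mathsf p=h_k'(\xi\cdot n). \tag{7}$$
Set $\Phi_\infty=\Psi$. By (4), the arc $(u,\xi,\mathsf p)=(re_1,r'e_1,P)$ solves (7) for $k=\infty$, with the last equation replaced by $\xi\cdot n=\lambda$.

Consider the change of variables
$$(u,\xi,\mathsf p)\mapsto(u,\zeta,J):=(u,\,S_ke_1,\,\xi\cdot n).$$
The derivative of $(\zeta,J)$ in $(\xi,\mathsf p)$ is $\begin{pmatrix}\mathsf A&n\\ n^T&0\end{pmatrix}$, where $\mathsf A=D_\xi^2\Phi_k$ is positive definite near the arc for large $k\le\infty$. This matrix is invertible. The changes of variables converge in $C^1$, and the limit is injective on the compact arc.

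They therefore have smooth inverses $\xi_k(u,\zeta,J)$, $\mathsf p_k(u,\zeta,J)$ on a fixed neighbourhood of the image arc. These inverses converge uniformly, and
$$\partial_J\mathsf p_k=-(n\cdot\mathsf A^{-1}n)^{-1}<0.$$
Together with (6) and $h_k''\ge0$, this shows that $h_k'(J)=\mathsf p_k(u,\zeta,J)$ has a unique root $J_k(u,\zeta)$ near $\lambda$. The root is smooth and tends uniformly to $\lambda$.

Substituting it turns (7) into a smooth first-order system for $(u,\zeta)$. Its vector field converges uniformly, near the limit trajectory, to the smooth vector field of the case $k=\infty$. By Gronwall's inequality, with the Lipschitz constant of the limit field, the solutions with the limit's initial data exist on $[-L,L]$ and converge uniformly. Then $u'=\xi_k$ and $\mathsf p_k$ converge uniformly too. This proves the claim.

### Step 4. Bifurcation

For large $k$, $y^k$ is a deformation. Also $W_k$ is strongly elliptic near the range of $\nabla y^k$, because $D^2\Phi_k>0$ there, $h_k''\ge0$, and $\det$ is affine along rank-one lines.

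The field $v^k=w\circ y^k$ is supported in $B_\rho$ and tends to $v$ in $C^1$. It satisfies $\operatorname{cof}\nabla y^k:\nabla v^k=0$ exactly, so $h_k''$ does not appear in the second variation of $W_k$ at $y^k$ in the direction $v^k$. By the claim, this second variation tends to $\mathcal Q<0$. Fix $k$ for which it is negative.

On $\overline\Omega$ consider the smooth family of equilibrium deformations
$$y_t(x)=\frac{y^k(tx)-y^k(0)}t\quad(0<t\le\rho),\qquad y_0(x)=\nabla y^k(0)x .$$
The form $Q_0$ is positive definite, by strong ellipticity and Plancherel's theorem. The form $Q_\rho$ is negative on $v^k(\rho\,\cdot)$. Lemma 4 gives an equilibrium $y_{t,a}$ with $a\ne0$ so small that $y_{t,a}$ is a deformation. Then $s_ky_t$ and $s_ky_{t,a}$ are the required equilibria of $W$. ∎

## 4. Proof of Theorem 2

Here $\Omega=B$. Write $x'=(x_1,x_2)$, let $F'$ be the first two columns of $F$, and let $\nabla'$ be the gradient in $x'$. For $N\ge1$ and $t\in[0,3]$ put
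$$y_t(x)=R_{Ntx_3}x,\qquad q(F)=|F'|^2+N^{-2}|Fe_3|^2,\qquad d(F)=|F'^TF'-I_2|.$$
Each $y_t$ is a diffeomorphism of $\overline B$, and
$$\det\nabla y_t=1,\qquad d(\nabla y_t)=0,\qquad q(\nabla y_t)=2+N^{-2}+t^2|y_t'|^2. \tag{8}$$

The first Dirichlet eigenvalue of the unit disc is $j_{0,1}^2\approx5.78$. The first eigenvalue among odd functions is $j_{1,1}^2\approx14.68$. We use only that $9$ lies between them.

### Step 1. Choice of $N$

We claim that for large $N$ there is $v\in C_c^\infty(B;\mathbb R^3)$ such that, at $t=3$,
$$\operatorname{cof}\nabla y_t:\nabla v=0,\qquad \int_B\big(q(\nabla v)-9|v'|^2\big)<0. \tag{9}$$
We use oscillating layers, as in the study of conjugate points of ideal fluids [15].

Choose an axisymmetric $\phi\in C_c^\infty(B)$, supported near the equatorial disc, with $\int(|\nabla'\phi|^2-9\phi^2)<0$. Let
$$\psi=m^{-1}\phi\sin(mx_3),\qquad w=(\partial_3\psi,0,-\partial_1\psi),\qquad v=w\circ y_t .$$
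The constraint holds because $\operatorname{div}w=0$. Let $\partial_\theta=(e_3\times x)\cdot\nabla$ act on Cartesian components. The integral in (9) equals
$$\int_B\big(|\nabla'w|^2+|3\partial_\theta w+N^{-1}\partial_3w|^2-9|w'|^2\big).$$
We have $\partial_\theta w_1=0$ and $\nabla'w_3=O(1/m)$. Letting $N\to\infty$ and then $m\to\infty$ gives the limit $\frac12\int(|\nabla'\phi|^2-9\phi^2)<0$. This proves the claim, and we fix such an $N$.

### Step 2. A preliminary energy

Let $\Sigma=\{\nabla y_t(x):t\in[0,3],\,x\in\overline B\}$, and take $M>\max_\Sigma|F|^2$. Choose:

- a smooth compactly supported $\chi(F)$, depending only on $|F|$, equal to $1$ for $|F|^2\le M$;
- a smooth convex $\beta$, zero on $(-\infty,0]$ and positive on $(0,\infty)$, with $\beta(s)/s^2\to1$ as $s\to\infty$;
- $b,\vartheta\in C_c^\infty(\mathbb R)$ with $b(s)=s$ and $\vartheta(s)=s^2$ near $0$.

For $k,\delta>0$ and $\varepsilon\in(0,1]$ define
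$$
\begin{aligned}
g_1(F,H,J)={}&\tfrac12q(F)+\tfrac12b(J-1)\chi(F)q(F)+\tfrac k2(J-1)^2+\beta(|F|^2-M)\\
&+\delta\big(|H|^2-\chi(F)|\operatorname{cof}F|^2\big)+\delta\varepsilon^2\chi(F)\,\vartheta\big(d(F)^2/\varepsilon^2\big).
\end{aligned}
$$
The last term has $C^2$ norm at most $C\delta$, uniformly in $\varepsilon$. Fix $\delta$ and $b$, with $\delta$ and $\sup|b|$ so small that $D_F^2g_1[G,G]\ge\frac12q(G)$. The second term has bounded second derivatives. So there is $k_0$, independent of $\varepsilon$, such that $D^2g_1$ is uniformly positive definite on $\mathbb M\times\mathbb M\times\mathbb R$ for $k\ge k_0$.

Let $W_1(F)=g_1(F,\operatorname{cof}F,\det F)$, with energy $E_1$. Then $W_1$ is strongly elliptic, $W_1\ge c|F|^4-C$, and $W_1(RFR_\theta)=W_1(F)$ for $R\in SO(3)$. Near $\Sigma$,
$$W_1(F)=\tfrac12q(F)\det F+\tfrac k2(\det F-1)^2+\kappa\,d(F)^4,\qquad\kappa=\delta\varepsilon^{-2}. \tag{10}$$

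On $\Sigma$ the stress is $F\operatorname{diag}(1,1,N^{-2})+\frac12q(F)\operatorname{cof}F$. Along $y_t$ these two terms have divergences $-t^2(y_t',0)$ and $t^2(y_t',0)$, by (8). So every $y_t$ is an equilibrium.

The second variation $Q_t$ does not depend on $\varepsilon$. It depends on $k$ only through the term $k\int(\operatorname{cof}\nabla y_t:\nabla v)^2$. By (8), (10) and Lemma 5,
$$Q_t(v)=\int_B\big(q(\nabla v)-t^2|v'|^2\big)\qquad\text{if }\operatorname{cof}\nabla y_t:\nabla v=0. \tag{11}$$

### Step 3. Choice of $k$: the first instability breaks symmetry

The circle acts on maps by $(\theta\cdot v)(x)=R_\theta v(R_{-\theta}x)$. This action preserves $E_1$ and fixes each $y_t$. Call $v$ *symmetric* if $\pi\cdot v=v$, and *antisymmetric* if $\pi\cdot v=-v$.

If $v\in H_0^1$ is symmetric, then $v'$ is odd on each horizontal disc, so $\int|\nabla'v'|^2\ge j_{1,1}^2\int|v'|^2$. Hence the integral in (11) is positive for every symmetric $v\ne0$ and every $t\in[0,3]$.

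It follows that, for large $k$,
$$Q_t(v)>0\qquad\text{for all symmetric }v\neq0\text{ and all }t\in[0,3]. \tag{12}$$
Otherwise there are $k_j\to\infty$, $t_j\to t$ and symmetric $v_j$ with $\|v_j\|_2=1$ and nonpositive second variation. Gårding's inequality for $k_0$ bounds $v_j$ in $H_0^1$ and forces $\operatorname{cof}\nabla y_{t_j}:\nabla v_j\to0$ in $L^2$. A weak limit $v$ is symmetric, nonzero, and satisfies the constraint in (11). The form for $k_0$ is weakly lower semicontinuous, again by Gårding's inequality. So the integral in (11) is nonpositive, a contradiction.

Fix such a $k$. The form $Q_0$ is coercive, while $Q_3$ takes a negative value by (9) and (11). Let
$$t_*=\inf\{t:Q_t\text{ takes a negative value}\}\in(0,3).$$
Then $Q_{t_*}\ge0$, and there are $t_n\downarrow t_*$ such that each $Q_{t_n}$ takes a negative value. Symmetric and antisymmetric fields are $Q_t$-orthogonal. So by (12), every $v$ with $Q_{t_*}(v)=0$ is antisymmetric.

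We now apply Lemma 3, with $V$ independent of $\varepsilon$. The action preserves $V$ and commutes with $\Pi$. By uniqueness, $y_{t,\theta\cdot a}=\theta\cdot y_{t,a}$. Thus $f_t$ is invariant and $T_t$ is equivariant.

### Step 4. Choice of $\varepsilon$

We show that, for large $\kappa$, the point $0$ is a strict local minimum of $f_{t_*}$.

Let $y_a^0$ and $f^0$ be the objects of Lemma 3 at $t_*$ for the energy without the last term of $g_1$. The map $T=T_{t_*}$ is the same for both energies. By (8) and (10), $y_a^0$ solves the equation defining $y_{t_*,a}$ up to an error $O(|a|^3)$ in $C^{0,\gamma}$. Hence $y_{t_*,a}-y_a^0=O(|a|^3)$ in $C^{2,\gamma}$. This difference lies in $\ker\Pi$, so by (2) it changes the unperturbed energy by $O(|a|^6)$. Therefore
$$f_{t_*}(a)=f^0(a)+\kappa\,\nu(a)^4+O_\kappa(|a|^5),\qquad \nu(a):=\big\|2\operatorname{sym}\big((\nabla'y_{t_*})^T\,\nabla'Ta\big)\big\|_{L^4}.$$

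Let $V_0$ be the kernel of the nonnegative form $D^2f^0(0)$, and let $a_1$ be the component of $a$ orthogonal to $V_0$. For $a\in V_0$, (3) gives $Q_{t_*}(Ta)=0$, so $a=\Pi Ta$ is antisymmetric. Thus $f^0$ is even on $V_0$, and its cubic Taylor term vanishes there. Consequently
$$f^0(a)\ge 2c|a_1|^2-C|a_1||a|^2-C|a|^4\ge c|a_1|^2-C'|a|^4 .$$

The seminorm $\nu$ is a norm on $V_0$. Indeed, let $a\in V_0$ with $\nu(a)=0$, and put $v=Ta$ and $u=R_{Nt_*x_3}^Tv$. Then $\operatorname{sym}\nabla'u'=0$, so $u'$ is an infinitesimal rigid motion on each horizontal disc. It vanishes on the boundary of the disc, so $u'=0$. Hence $\nabla v=e_3\otimes\nabla v_3$. Strong ellipticity and $Q_{t_*}(v)=0$ give $v=0$, and so $a=0$.

Thus $\nu(a)+|a_1|$ is a norm on $V$, and $\nu(a)^4\ge c|a|^4-C|a_1|^4$. Altogether
$$f_{t_*}(a)\ge c|a_1|^2-C\kappa|a_1|^4+(c\kappa-C')|a|^4-O_\kappa(|a|^5),$$
with $c,C,C'$ independent of $\kappa$. Fix $\varepsilon$ so that $c\kappa>C'$. Then there is $r_0>0$ with
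$$f_{t_*}(a)>0\qquad\text{for }0<|a|\le r_0. \tag{13}$$

### Step 5. Rigidity relative to the reference configuration

**Lemma 6.** *There are $\delta_0,c_1>0$ with the following property. Let $|t-t_*|\le\delta_0$, $z\in y_t+W_0^{1,4}$ and $\|z-y_t\|_\infty\le\delta_0$. Then $a=\Pi(z-y_t)$ satisfies $|a|\le r_0$, and*
$$E_1(z)\ge E_1(y_t)+f_t(a)+c_1\|\nabla z-\nabla y_{t,a}\|_2^2 . \tag{14}$$

The proof is a blow-up argument of the kind used in sufficiency theorems for local minimizers [10], with the truncation of [5, 11].

*Proof.* The bound on $a$ holds for small $\delta_0$. Suppose that (14) fails for all $\delta_0,c_1$. Then there are maps $z_j$, with reference configurations $\bar y_j\to y_{t_*}$ in $C^2$, such that $u_j=z_j-\bar y_j$ and $\ell_j=\|\nabla u_j\|_2>0$ satisfy
$$\Pi u_j=0,\qquad\|u_j\|_\infty\to0,\qquad E_1(z_j)-E_1(\bar y_j)\le o(\ell_j^2).$$
By (2), $\int DW_1(\nabla\bar y_j):\nabla u_j=0$.

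Write $\mathsf m(F)=(F,\operatorname{cof}F,\det F)$. Uniform convexity of $g_1$ gives
$$\mathcal B(F,G):=W_1(F+G)-W_1(F)-Dg_1(\mathsf m(F))\cdot\big(\mathsf m(F+G)-\mathsf m(F)\big)\ge c|G|^2 .$$
Expanding the minors, we get
$$E_1(z_j)-E_1(\bar y_j)=\int_B\Big(\mathcal B(\nabla\bar y_j,\nabla u_j)+S_j:\operatorname{cof}\nabla u_j+P_j\det\nabla u_j\Big).$$
Here $P_j=\partial_Jg_1$ and $S_j=\partial_Hg_1+P_j\nabla\bar y_j$, with the derivatives evaluated at $\mathsf m(\nabla\bar y_j)$. Both converge in $C^1$. Let $S$ be the limit of $S_j$.

Pass to a subsequence with $\hat u_j=u_j/\ell_j\rightharpoonup\hat u$ in $H_0^1$, hence strongly in $L^2$. Minors are divergences, so integration by parts gives
$$\Big|\int P_j\det\nabla u_j\Big|\le C\|u_j\|_\infty\,\ell_j^2=o(\ell_j^2).$$
It also writes $\int S_j:\operatorname{cof}\nabla\hat u_j$ as a sum of terms of the form $\int(\partial S_j)\,\hat u_j\,\partial\hat u_j$, which pass to the limit. Hence
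$$c\le\limsup_j\ \ell_j^{-2}\int\mathcal B(\nabla\bar y_j,\nabla u_j)\le-\int S:\operatorname{cof}\nabla\hat u. \tag{15}$$
In particular $\hat u\ne0$, and so $\ell_j=\|u_j\|_2/\|\hat u_j\|_2\to0$.

Let $\chi_j$ be the indicator function of $\{|\nabla\hat u_j|\le\ell_j^{-1/2}\}$. Then $\chi_j\nabla\hat u_j\rightharpoonup\nabla\hat u$ in $L^2$, and $\chi_j\nabla u_j\to0$ uniformly. Use $\mathcal B\ge0$ where $\chi_j=0$, and Taylor expansion where $\chi_j=1$. Weak lower semicontinuity of nonnegative quadratic forms gives
$$\liminf_j\ \ell_j^{-2}\int\mathcal B(\nabla\bar y_j,\nabla u_j)\ge\frac12\int D_G^2\mathcal B(\nabla y_{t_*},0)[\nabla\hat u,\nabla\hat u].$$
The right side equals $\frac12Q_{t_*}(\hat u)-\int S:\operatorname{cof}\nabla\hat u$. By (15), $Q_{t_*}(\hat u)\le0$. Since $\Pi\hat u=0$ and $\hat u\ne0$, this contradicts (1). ∎

### Step 6. The global minimizers

For $\eta,K>0$ add a convex penalty:
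$$W_2(F)=W_1(F)+K\beta(|F'|^2-2-\eta).$$
Let $E_2$ be its energy. Suppose that $z=y_t$ on $\partial B$ and $E_2(z)\le E_2(y_t)=E_1(y_t)$. Then, with $C$ independent of $t,\eta,K$,
$$\|z-y_t\|_{W^{1,4}}\le C,\qquad K\int_B\beta(|\nabla'z|^2-2-\eta)\le C .$$
Since $\nabla'y_t$ depends only on $x_3$ and $|\nabla'y_t|^2=2$,
$$\int_B\big(|\nabla'z|^2-2\big)=\int_B|\nabla'(z-y_t)|^2 .$$
By Jensen's inequality this is at most $2\eta|B|$ once $K\beta(\eta)|B|>C$. Poincaré's inequality then gives $\|z-y_t\|_2^2\le C\eta$. Bounded sets of $W^{1,4}(B)$ are precompact in $C(\overline B)$. So we can fix $\eta$, and then $K$, such that for all $t\in[0,3]$,
$$E_2(z)\le E_2(y_t)\quad\Longrightarrow\quad\|z-y_t\|_\infty\le\delta_0. \tag{16}$$

Let $\mathcal R_n$ be the compact set of minimizers of $f_{t_n}$ on $\{|a|\le r_0\}$. By (3) the minimum is negative. By (13) and continuity, $\sup_{\mathcal R_n}|a|\to0$. Fix $n$ so large that $t_n-t_*\le\delta_0$ and the following hold for all $a\in\mathcal R_n$.

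- $|a|<r_0$, so $y_{t_n,a}$ is an equilibrium.
- $y_{t_n,a}$ is a deformation, with $\det\nabla y_{t_n,a}>\frac34$ and $|\nabla'y_{t_n,a}|^2<2+\eta$. Its boundary values force its image to be $\overline B$.
- $a$ is not symmetric.

To see the last point, note that $D^2f_{t_*}(0)$ is positive definite on symmetric elements of $V$, by (3) and (12). Since $f_t(0)=0$ and $\nabla f_t(0)=0$, we get $f_t(a)\ge0$ for all symmetric $a$ near $0$, uniformly for $t$ near $t_*$.

The penalty vanishes on $y_{t_n,a}$ for $a\in\mathcal R_n$, so these maps have energy $E_1(y_{t_n})+\min f_{t_n}$. By (16), $E_2\ge E_1$ and (14), every other map with the same boundary values has strictly larger energy. Hence the set of global minimizers of $E_2$ is exactly
$$\mathcal M=\{y_{t_n,a}:a\in\mathcal R_n\}.$$
This set is invariant under the circle action, and no element is fixed by $\theta=\pi$. Every stabilizer is therefore finite, and every orbit is a circle.

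### Step 7. The natural state and the determinant constraint

Put
$$W_3(F)=W_2(F/2)+K'(\det F-4).$$
The set $\Gamma=\{2\nabla z(x):z\in\mathcal M,\ x\in\overline B\}$ is compact, and $\det>6$ on it. Choose $K'>0$ so large that
$$W_3>W_{\rm MR}+1\ \text{ on }\Gamma,\qquad W_3<W_{\rm MR}-1\ \text{ on }SO(3).$$
Let $\mu$ be smooth and convex, with $\mu(s)=\max(s,0)$ for $|s|\ge1$. On $\mathbb M_+$ define the regularized maximum
$$W=W_{\rm MR}+\mu(W_3-W_{\rm MR}).$$
Then $W$ is smooth and frame-indifferent, and $W\ge\max(W_3,W_{\rm MR})$. It equals $W_{\rm MR}$ near $SO(3)$ and $W_3$ near $\Gamma$. This proves assertion 2.

Both $W_3$ and $W_{\rm MR}$ have smooth representatives $g_3$, $g_{\rm MR}$ with positive definite Hessians. The function $g=g_{\rm MR}+\mu(g_3-g_{\rm MR})$ represents $W$. Since $0\le\mu'\le1$ and $\mu''\ge0$,
$$D^2g\ge\mu'D^2g_3+(1-\mu')D^2g_{\rm MR}>0 .$$
This proves assertion 1.

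Finally let $\tau=Nt_n$, and let $y=2z$ have finite energy and boundary values $2y_{t_n}$. Then $z\in W^{1,4}$, so $\int_B\det\nabla y=8|B|$. Hence
$$E(y)\ge\int_BW_3(\nabla y)=E_2(z)+4K'|B|,$$
with equality when $z\in\mathcal M$. The minimizers of $E$ are therefore exactly the maps $2z$ with $z\in\mathcal M$. They are equilibria because $W=W_3$ near $\Gamma$. Assertions 3 and 4 now follow from Step 6. ∎
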